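\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\def\bC{{\mathbb C}}
\def\bF{{\mathbb F}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\fS{{\mathfrak S}}
\def\sA{{\mathsf A}}
\def\sD{{\mathsf D}}
\def\Aut{\mathrm{Aut}}
\def\Symp{\mathrm{Symp}}
\def\Mod{\mathrm{Mod}}

\begin{document}

\title[Symplectic Del Pezzo fibrations]{On symplectic Del Pezzo fibrations of degree at least 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
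We prove that symplectic Del Pezzo fibrations of degree at least 4 over the sphere are algebraic, and we classify those of degree 4.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed symplectic six-manifold with a Lefschetz fibration $\pi\colon X\to S^2$. The vanishing cycles are Lagrangian spheres $L_1,\dots,L_n$ in a smooth fiber $F$, and their Dehn twists satisfy
\begin{equation}
\label{eqn.relation}
\tau_{L_1}\cdots\tau_{L_n}=1\quad\text{in }\pi_0\Symp(F).
\end{equation}
Conversely, every such relation gives a symplectic six-manifold. The holomorphicity problem asks when the fibration is deformation equivalent to a morphism from a projective threefold to $\bP^1$.

In real dimension four the problem has been much studied. Genus one fibrations are holomorphic by Moishezon and Livn\'e \cite{Moi}. Siebert and Tian \cite{ST} proved the same in genus two, assuming irreducible fibers and transitive monodromy; with reducible fibers there are counterexamples \cite{OS}. In dimension six we know of no earlier holomorphicity theorem for a fiber with infinite symplectic mapping class group. Among Del Pezzo surfaces this group first becomes infinite in degree 4, as Seidel discovered \cite{SeiLect}.

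Mori theory suggests a class of fibrations to consider. We call $\pi$ a \emph{symplectic Del Pezzo fibration} if $b_2(X)=2$ and $c_1(F)\cdot[\omega]>0$, and we call $c_1(F)^2$ its degree. In this paper we solve the holomorphicity problem for these fibrations in degree at least 4: they are all algebraic (Theorem \ref{thm.main}). In degree 4 the number $n$ of singular fibers is a multiple of $4$ and is at least $16$. There are two fibrations for $n=16$, two for $n=20$, and one for each larger value (Theorem \ref{thm.classification}). Degrees 1, 2, and 3 are not treated here.

Fine and Panov \cite{FP} asked whether there is a non-K\"ahler closed symplectic six-manifold with $c_1=[\omega]$; see \cite{LP} for results in the presence of a circle action. We show that there is none, up to deformation, among Del Pezzo fibrations of degree 4. Such a manifold is deformation equivalent to one of two Fano threefolds (Corollary \ref{cor.fano}).

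The main case is degree 4. An algebraic family of intersections of two quadrics in $\bP^4$ has a spectral curve, of degree 5 over the base, parametrizing the singular quadrics. Hassett, Kresch, and Tschinkel \cite{HKT} recover the family from this curve and a double cover. A symplectic fibration comes with no quadrics. However, results of Seidel and Evans \cite{Evans} allow us to read \eqref{eqn.relation} as a relation among spherical braids, and this defines a smooth surface in a sphere bundle which takes the place of the spectral curve. The isotopy theorem of Siebert and Tian makes it algebraic, and we then build an algebraic family with the given monodromy. To return from monodromy to six-manifolds, we prove that a Lagrangian sphere in $F$ is determined by its Dehn twist.

Section \ref{sect.lefschetz} explains how a fibration is recovered from its vanishing cycles, and Section \ref{sect.symp} collects known results on symplectomorphism groups. In Section \ref{sect.twists} we study Dehn twists in degree 4. Spectral curves are introduced in Section \ref{sect.spectral} and used in Section \ref{sect.families} to construct algebraic families. The main theorems are proved in Section \ref{sect.main}. Section \ref{sect.examples} gives equations for the fibrations of degree 4 with $c_1^3>0$ and computes the Gromov--Witten invariants that we need. An Appendix treats loops of symplectomorphisms in degree 6.

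\section{Lefschetz fibrations}
\label{sect.lefschetz}

Varieties are defined over $\bC$. Let $(X,\omega)$ be a closed connected symplectic six-manifold.

\begin{defi}
\label{defn.lefschetz}
A \emph{Lefschetz fibration} is a smooth map $\pi\colon X\to S^2$ with finitely many critical points, lying in distinct fibers, such that:
\begin{itemize}
\item[(i)] $\omega$ is nondegenerate on $\ker d\pi$ at every regular point;
\item[(ii)] near each critical point and its image there are complex coordinates, called a \emph{Morse chart}, in which $\omega$ is K\"ahler and $\pi=z_1^2+z_2^2+z_3^2$.
\end{itemize}
Two fibrations are \emph{equivalent} if they are related by diffeomorphisms and by deformations of the pair $(\omega,\pi)$ through Lefschetz fibrations. A fibration is \emph{algebraic} if $X$ is a projective threefold, $\pi$ is a morphism to $\bP^1$, and $\omega$ is K\"ahler.
\end{defi}

Choose an area form $\beta$ on $S^2$ with $\omega^2\wedge\pi^*\beta\ge0$. Then $\omega+N\pi^*\beta$ is symplectic for all $N\ge0$. For any closed form $\omega$ satisfying (i) and (ii), it is symplectic for large $N$. So in constructing equivalences we may use arbitrary closed forms satisfying (i) and (ii).

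A system of disjoint paths from a base point to the critical values, ordered in the usual way, determines vanishing cycles $L_1,\dots,L_n\subset F$ up to Hamiltonian isotopy. The monodromy around the $i$th critical value is $\tau_{L_i}$, whence \eqref{eqn.relation}; see \cite{SeiLES,SeiLect}.

A closed symplectic four-manifold with $c_1=[\omega]$ is symplectomorphic to a Del Pezzo surface with a K\"ahler form in the anticanonical class. This combines work of Gromov, McDuff, Taubes, Liu, and Ohta--Ono; see \cite{Sal}. Del Pezzo surfaces will always carry such forms.

\begin{lemm}
\label{lem.betti}
Let $\pi\colon X\to S^2$ be a Lefschetz fibration whose vanishing cycles span a subspace of dimension $r$ in $H_2(F,\bQ)$. If $b_1(F)=0$ then
\[
b_2(X)=1+b_2(F)-r.
\]
For a symplectic Del Pezzo fibration of degree at least $4$, the fiber is, after rescaling $\omega$, one of $\bP^2$, $\bP^1\times\bP^1$, or a Del Pezzo surface of degree $6$, $5$, or $4$. The vanishing cycles span $c_1(F)^\perp$ over $\bQ$.
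\end{lemm}

\begin{proof}
Let $X_B$ be the preimage of a disc $B$ containing the critical values. It is obtained from $F\times B$ by attaching $3$-handles along the $L_i$. We have $H_k(X,X_B)\cong H_{k-2}(F)$, so when $b_1(F)=0$ there is an exact sequence
\[
0\to H_2(F,\bQ)/\langle L_1,\dots,L_n\rangle\to H_2(X,\bQ)\to\bQ\to0.
\]

A symplectic four-manifold with $c_1\cdot[\omega]>0$ is a blow-up of a rational or ruled surface \cite{Liu}. If also $c_1^2>0$ then it is rational, so $b_1(F)=0$. Thus $b_2(X)=2$ means that the $L_i$ span a hyperplane. Both $c_1(F)$ and $[\omega]$ vanish on this hyperplane, so they are positively proportional. A Lagrangian sphere represents a \emph{root}, i.e., a class of square $-2$ orthogonal to $c_1(F)$. For the blow-up of $\bP^2$ in one or two points the roots do not span $c_1(F)^\perp$.
\end{proof}

The next lemma is standard for exact fibrations, cf.\ \cite[\S1]{SeiLES}. We include a proof in the form that we need.

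\begin{lemm}
\label{lem.reconstruct}
Let $\pi\colon X\to S^2$ and $\pi'\colon X'\to S^2$ be Lefschetz fibrations with vanishing cycles $L_i\subset F$ and $L'_i\subset F'$, $1\le i\le n$. Let $\varphi\colon F\to F'$ be a symplectomorphism with $\varphi(L_i)$ Hamiltonian isotopic to $L_i'$ for every $i$. After deforming the forms near the critical points, there are discs $B$, $B'$ containing the critical values and a fiber-preserving diffeomorphism
\[
\Phi\colon\pi^{-1}(B)\to\pi'^{-1}(B')
\]
which is symplectic on fibers and is the identity in suitable Morse charts.

In symplectic trivializations over the complementary discs, the restriction of $\Phi$ over $\partial B$ is a loop of symplectomorphisms. If this loop is contractible, the fibrations are equivalent.
\end{lemm}

\begin{proof}
In a Morse chart choose a K\"ahler potential $\psi$ with $\psi(0)=0$ and $\psi\ge2c|z|^2$, $c>0$. Replace it by a regularized maximum of $\psi$ and $c|z|^2+\delta$, for small $\delta>0$. The two forms are joined by a segment of K\"ahler forms. After rescaling the chart, we may therefore assume that the form is standard near every critical point. We may also assume that each path ends along the positive real axis of its chart.

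Fix $i$, and consider the fibers $F_\epsilon$ and $F'_\epsilon$ over a small $\epsilon>0$ in the $i$th charts. Transporting $\varphi$ along the paths and applying a Hamiltonian isotopy, we get $\varphi_i\colon F_\epsilon\to F'_\epsilon$ taking one vanishing cycle onto the other. The charts identify neighborhoods of these spheres, $O(3)$-equivariantly, with a neighborhood of the zero section in $T^*S^2$. Every diffeomorphism of $S^2$ is isotopic to an element of $O(3)$. After a further Hamiltonian isotopy and an orthogonal change of chart, $\varphi_i$ is thus the identity on the zero section. Conjugating by fiberwise dilations joins its germ to the identity. Cutting off the Hamiltonian of this isotopy, we make $\varphi_i$ the identity near the zero section.

Radial parallel transport identifies the complement of the vanishing cycle in each nearby fiber with the smooth locus of the singular fiber. Using these identifications on both sides, extend $\varphi_i$ over the disc of radius $\epsilon$. The extension is the identity in the charts near the vanishing cycles and the critical point, so it is smooth.

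The isotopies used above define $\Phi$ over the paths. We now have $\Phi$ over the union of the paths and the small discs, and it extends to a regular neighborhood $B$ of this union.

If the boundary loop is contractible, then $\Phi$ extends to a fiberwise symplectic diffeomorphism $X\to X'$. The forms $\omega$ and $\Phi^*\omega'$ agree on the fibers and near the critical points. Their convex combinations satisfy (i) and (ii) of Definition \ref{defn.lefschetz}.
\end{proof}

\section{Symplectomorphisms of Del Pezzo surfaces}
\label{sect.symp}

Let $F$ be one of the surfaces in Lemma \ref{lem.betti}. In the order listed there, the root systems are
\[
\emptyset,\quad\sA_1,\quad\sA_1\times\sA_2,\quad\sA_4,\quad\sD_5.
\]
The Weyl group $W$ is the group of isometries of $H_2(F,\bZ)$ fixing $c_1(F)$. We write $\Symp_h(F)$ for the kernel of $\Symp(F)\to W$.

\begin{theo}[Gromov \cite{Gromov}, Evans \cite{Evans}]
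\label{thm.evans}
\
\begin{itemize}
\item[(i)] For $\bP^2$ and $\bP^1\times\bP^1$, the group $\Symp_h(F)$ deformation retracts onto $PU(3)$ and $SO(3)\times SO(3)$, respectively.
\item[(ii)] In degree $6$ it is weakly equivalent to a two-torus, and in degree $5$ it is weakly contractible.
\item[(iii)] In degree $4$ its components are weakly contractible, and its group of components is isomorphic to $\pi_1(M_{0,5})$.
\end{itemize}
\end{theo}

\begin{theo}[Borman--Li--Wu \cite{BLW}]
\label{thm.blw}
The group $\Symp_h(F)$ acts transitively on the Lagrangian spheres in a given homology class.
\end{theo}

In degree at least 5 the surface $F$ has no moduli, and $\Aut(F)=\Aut^\circ(F)\rtimes W$. We take the form to be invariant under a maximal compact subgroup of $\Aut(F)$.

\begin{coro}
\label{cor.high}
Suppose that $F$ has degree at least $5$. Homologous Lagrangian spheres in $F$ are Hamiltonian isotopic. Every element of $\pi_1\Symp(F)$ is represented by the restriction to $S^1$ of a cocharacter $\bC^*\to\Aut(F)$.
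\end{coro}

\begin{proof}
The first assertion, originally due to Hind \cite{Hind} and Evans \cite{EvansSph}, holds because $\Symp_h(F)$ is connected. The second follows from Theorem \ref{thm.evans} and, in degree 6, from the Appendix, since every loop in a compact Lie group is homotopic to a homomorphism.
\end{proof}

\section{Dehn twists on degree 4 Del Pezzo surfaces}
\label{sect.twists}

Let $F\subset\bP^4$ have degree 4. The roots are $\pm e_i\pm e_j$, $1\le i<j\le5$, and
\[
W=A\rtimes\fS_5,\qquad A\cong(\bZ/2\bZ)^4,
\]
where $A$ consists of the even sign changes. The five pairs $\pm e_i$ correspond to the five singular quadrics containing $F$. The projections of the $16$ lines to $c_1(F)^\perp\otimes\bQ$ form one of the two $W$-orbits of vectors $\frac12\sum\pm e_i$.

\begin{lemm}
\label{lem.roots}
Let $G\subset W$ be generated by the reflections in a set $R$ of roots, and suppose that its image in $\fS_5$ is transitive. If $R$ spans $c_1(F)^\perp\otimes\bQ$ then $G=W$. Otherwise $G$ fixes the class of a line.
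\end{lemm}

\begin{proof}
Regard $\pm e_i\pm e_j$ as an edge joining $i$ and $j$, and choose four elements of $R$ forming a spanning tree. After changing the signs of some $e_i$, they are of the form $e_i-e_j$. Their reflections generate $\fS_5$. If $R$ contains a root $\pm(e_i+e_j)$, then it spans and $G=W$. If not, then $R$ does not span, and $G$ fixes both vectors $\pm\frac12\sum e_i$. One of these corresponds to a line.
\end{proof}

Marked surfaces of degree 4 are parametrized by $M_{0,5}$, and the moduli stack of smooth surfaces is
\begin{equation}
\label{eqn.stack}
\cM=[M_{0,5}/W]=[M_{0,5}/\fS_5]\times_{B\fS_5}BW.
\end{equation}
The first projection records the singular members of the pencil of quadrics, and $A$ is the group of automorphisms acting trivially on the pencil; see \cite[\S\S6, 8, 9]{HKT}. Let $\Mod$ be the mapping class group of the sphere with five unordered points. Then
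\[
\Gamma:=\pi_1(\cM)=\Mod\times_{\fS_5}W,
\]
an extension of $\Mod$ by $A$. It acts on the family $\cS\to\cT$ of marked surfaces over the universal cover $\cT$ of $M_{0,5}$. By Moser's lemma we obtain the monodromy homomorphism
\[
m\colon\Gamma\to\pi_0\Symp(F).
\]

\begin{prop}
\label{prop.gamma}
The homomorphism $m$ is an isomorphism.
\end{prop}

\begin{proof}
Both groups surject onto $W$, so it suffices to consider
\[
\pi_1(M_{0,5})\to\pi_0\Symp_h(F).
\]
Seidel \cite[Ex.\ 1.13]{SeiLect} constructs a left inverse to this homomorphism. By Theorem \ref{thm.evans}(iii), the left inverse is a surjection between two copies of $\pi_1(M_{0,5})$. This group is finitely generated and residually finite, so every such surjection is bijective.
\end{proof}

We identify the two groups. Consider the surfaces $S_{u,\mu}\subset\bP^4$ given by
\begin{equation}
\label{eqn.model}
\begin{aligned}
q_1&=x_1^2+ux_2^2+x_3^2+x_4^2+x_5^2=0,\\
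q_2&=2x_1x_2+\mu_3x_3^2+\mu_4x_4^2+\mu_5x_5^2=0,
\end{aligned}
\end{equation}
with $\mu_3,\mu_4,\mu_5\in\bC$ distinct and $u$ small. We have
\[
\det(\lambda q_1-q_2)=(u\lambda^2-1)(\lambda-\mu_3)(\lambda-\mu_4)(\lambda-\mu_5).
\]
The surface is smooth for $u\ne0$. For fixed $\mu$, the total space over the $u$-disc is smooth, and $u$ has a single critical point, which is nondegenerate and lies at $(0:1:0:0:0)$. Take $F$ to be a smooth member of this family and let $L_0\subset F$ be the vanishing cycle. Then
\[
\tau_{L_0}=(\sigma,s)\in\Gamma,
\]
where $\sigma$ is the positive half twist exchanging $\pm u^{-1/2}$ along an arc through $\infty$, and $s$ is the reflection in $[L_0]$.

\begin{prop}
\label{prop.twists}
For every Lagrangian sphere $L\subset F$, the image of $\tau_L$ in $\Mod$ is a positive half twist. If $\tau_L=\tau_{L'}$ in $\Gamma$, then $L$ and $L'$ are Hamiltonian isotopic.
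\end{prop}

\begin{proof}
The group $W$ is transitive on roots. By Theorem \ref{thm.blw}, $\Gamma$ is therefore transitive on Hamiltonian isotopy classes of unoriented Lagrangian spheres. Since $\tau_{gL_0}=g\tau_{L_0}g^{-1}$, the first assertion follows. For the second, let $H\subset\Gamma$ be the stabilizer of the isotopy class of $L_0$, and let $Z$ be the centralizer of $\tau_{L_0}$. We have $H\subset Z$ and must prove equality.

The reflection $s$ acts on $A$ by exchanging two coordinates, so $Z\cap A$ has order $8$. The sign changes of $x_3,x_4,x_5$ form a subgroup of $A$ of order $8$. They act on the whole family \eqref{eqn.model} over the $u$-disc and preserve the Fubini--Study form, hence preserve $L_0$. Thus $Z\cap A\subset H$.

The image of $Z$ in $\Mod$ commutes with $\sigma^2$. This is the Dehn twist about the boundary of a large disc containing $\mu_3,\mu_4,\mu_5$ but not $\pm u^{-1/2}$. So the image of $Z$ preserves this circle up to isotopy, and it cannot exchange the two sides. It is therefore contained in the group generated by $\sigma$ and the braids on $\mu_3,\mu_4,\mu_5$ inside the disc.

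The element $\sigma$ is the image of $\tau_{L_0}\in H$. Given a braid, represent it by a path $\mu(t)$ and take $u$ sufficiently small. The surfaces $S_{u,\mu(t)}$ form a loop in $\cM$, with the two ends identified by a permutation of $x_3,x_4,x_5$. The vanishing cycles for $u\to0$ form a continuous family of Lagrangian spheres along this loop, and the permutation matches the spheres at the two ends. So the monodromy of the loop lies in $H$ and lifts the braid. Hence $H$ and $Z$ have the same image in $\Mod$, and $H=Z$.
\end{proof}

\section{Spectral curves}
\label{sect.spectral}

Let $p\colon M\to S^2$ be an oriented $S^2$-bundle.

\begin{defi}
A \emph{Hurwitz curve} is a closed oriented embedded surface $\Sigma\subset M$ such that $p|_\Sigma$ is an orientation-preserving local diffeomorphism outside finitely many points. These points lie in distinct fibers, and near each of them there are complex coordinates $(z,w)$, compatible with the orientations, in which $p=z$ and $\Sigma=\{w^2=z\}$.
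\end{defi}

The monodromy of a Hurwitz curve of degree 5 is a relation $\sigma_1\cdots\sigma_n=1$ among positive half twists in $\Mod$. Every such relation arises in this way. Indeed, over a disc we glue copies of the local model according to the $\sigma_i$. The relation says that the resulting bundle of five-pointed spheres over the boundary is trivial, so we may close it up with a product.

\begin{lemm}
\label{lem.connected}
A Hurwitz curve has at most one connected component containing ramification points.
\end{lemm}

\begin{proof}
Let $V$ be the vertical tangent bundle, $v$ its Euler class, and $f$ the class of a fiber. Then $v\cdot f=2$. Also $v^2=p_1(V)=0$, since $V\oplus\bR$ is pulled back from the base.

A component $C$ of degree $d$ has class $\frac d2v+af$ with $a\in\bQ$. The natural map from $V|_C$ to the normal bundle of $C$ vanishes exactly at the ramification points, each with index $+1$. Their number is therefore
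\[
C^2-v\cdot C=2a(d-1).
\]
So $a>0$ when $C$ is ramified. Two ramified components would have intersection number $da'+d'a>0$, whereas they are disjoint.
\end{proof}

\begin{theo}[Siebert--Tian \cite{ST}]
\label{thm.st}
A connected Hurwitz curve of degree at most $7$ is isotopic, through Hurwitz curves, to a curve that is holomorphic for some structure of Hirzebruch surface on $M\to S^2$.
\end{theo}

This is Theorem B of \cite{ST}, in the fibered form in which it is proved there: the isotopy consists of pseudoholomorphic curves for almost complex structures making $p$ pseudoholomorphic. The case of degree 6 gives their theorem on genus two fibrations. We use degree 5.

\begin{coro}
\label{cor.spectral}
Let $F$ have degree $4$, and let $L_1,\dots,L_n\subset F$ be Lagrangian spheres satisfying \eqref{eqn.relation} and spanning $c_1(F)^\perp\otimes\bQ$. Let $\sigma_i\in\Mod$ be the image of $\tau_{L_i}$. There is a smooth algebraic curve $D$ in a Hirzebruch surface, simply branched of degree $5$ over $\bP^1$, whose monodromy for a suitable marking and system of paths is $(\sigma_1,\dots,\sigma_n)$.
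\end{coro}

\begin{proof}
By Proposition \ref{prop.twists}, the $\sigma_i$ define a Hurwitz curve. Since the roots $[L_i]$ span, each $e_j$ occurs in one of them. So every sheet is moved by some $\sigma_i$, and every component is ramified. The curve is connected by Lemma \ref{lem.connected}, and Theorem \ref{thm.st} applies.
\end{proof}

\section{Algebraic families with prescribed vanishing cycles}
\label{sect.families}

We construct families by analytic gluing. The results are projective, because a compact complex manifold over $\bP^1$ whose anticanonical bundle is ample on every fiber is projective. As K\"ahler form we take the curvature of a fiberwise positive metric on the relative anticanonical bundle, plus a large multiple of $\pi^*\beta$. Such metrics can be patched by partitions of unity on the base.

\begin{prop}
\label{prop.realize}
Let $F$ be one of the surfaces in Lemma \ref{lem.betti}. Let $L_1,\dots,L_n\subset F$ be Lagrangian spheres satisfying \eqref{eqn.relation} and spanning $c_1(F)^\perp\otimes\bQ$. There is an algebraic Lefschetz fibration with fiber $F$ whose vanishing cycles, for a suitable system of paths, are Hamiltonian isotopic to $L_1,\dots,L_n$.
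\end{prop}

In degree 4 the construction is a version of the reconstruction from spectral data in \cite[\S10]{HKT}, arranged so as to keep track of the monodromy in $\Gamma$.

\begin{proof}
Suppose first that $F$ has degree 4. Take $D$ as in Corollary \ref{cor.spectral}. Let $U\subset\bP^1$ be the complement of the branch points, and let $\gamma_1,\dots,\gamma_n$ be the generators of $\pi_1(U)$ given by the paths. By \eqref{eqn.relation} there is a homomorphism
\[
\rho\colon\pi_1(U)\to\Gamma,\qquad\rho(\gamma_i)=\tau_{L_i}.
\]
The curve $D$ defines a holomorphic map from the universal cover of $U$ to $\cT$, equivariant for the composite of $\rho$ with $\Gamma\to\Mod$. Pull back $\cS$ and divide by $\pi_1(U)$, acting through $\rho$. We obtain a family of smooth surfaces over $U$ with spectral curve $D|_U$ and monodromy $\rho$.

Let $\Delta$ be a small disc around a branch point, and $\Delta^*$ the punctured disc. By \eqref{eqn.stack}, a family over $\Delta^*$ with spectral curve $D|_{\Delta^*}$ is determined up to isomorphism by the $A$-conjugacy class of its monodromy in $W$. For our family this monodromy is a reflection lying over a transposition $(ij)$. There are two such reflections, in $e_i-e_j$ and $e_i+e_j$, and they are conjugate under $A$.

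Embed $D|_\Delta\subset\bP^1\times\Delta$ in $\bP^2\times\Delta$ by the Veronese map, and blow it up. The total space is smooth. It is a family of degree 4 Del Pezzo surfaces with spectral curve $D|_\Delta$, whose central fiber has one node \cite[\S\S4, 6]{HKT}. Its monodromy in $W$ is a reflection over $(ij)$, so it is isomorphic to our family over $\Delta^*$. Gluing in these models gives an algebraic Lefschetz fibration. Its vanishing cycles $L'_i$ satisfy
\[
\tau_{L'_i}=\rho(\gamma_i)=\tau_{L_i},
\]
and we conclude by Proposition \ref{prop.twists}.

Now suppose that $F$ has degree at least 5. Let $U$ be the complement of any $n$ points of $\bP^1$. Sending $\gamma_i$ to the reflection in $[L_i]$ defines a homomorphism $\pi_1(U)\to W\subset\Aut(F)$, and hence a holomorphic $F$-bundle over $U$.

Every reflection in $W$ is the monodromy of a family over $\Delta$ with smooth total space whose central fiber is a Del Pezzo surface with one node. To see this, take Lefschetz pencils of hyperplane sections of the quadric threefold, of $(\bP^1)^3$, of the flag threefold, and of the quintic Del Pezzo threefold. Their vanishing cycles span the orthogonal complement of the Picard group of the threefold. They give the root systems $\sA_1$ in degree 8, $\sA_1$ and $\sA_2$ in degree 6, and $\sA_4$ in degree 5, so every $W$-orbit of roots occurs.

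Over $\Delta^*$ such a family is a holomorphic $F$-bundle. By Grauert's Oka principle \cite{Grauert}, it is determined by the conjugacy class of its monodromy in $\pi_0\Aut(F)=W$. So we may again glue in local models. The resulting vanishing cycles have classes $\pm[L_i]$, and Corollary \ref{cor.high} applies.
\end{proof}

\section{Algebraicity and classification}
\label{sect.main}

\begin{theo}
\label{thm.main}
Let $(X,\omega)$ be a closed symplectic six-manifold with $b_2(X)=2$. Let $\pi\colon X\to S^2$ be a Lefschetz fibration whose fiber $F$ satisfies
\[
c_1(F)\cdot[\omega]>0,\qquad c_1(F)^2\ge4.
\]
Then $\pi$ is equivalent to an algebraic fibration in Del Pezzo surfaces. In particular, $X$ is symplectic deformation equivalent to a smooth projective threefold.
\end{theo}

\begin{proof}
By Lemma \ref{lem.betti} and Proposition \ref{prop.realize}, there is an algebraic fibration $X'\to\bP^1$ with the same fiber and vanishing cycles. Lemma \ref{lem.reconstruct} identifies the two fibrations over discs $B$ and $B'$, and leaves an obstruction in $\pi_1\Symp(F)$. In degrees 4 and 5 this group is trivial by Theorem \ref{thm.evans}.

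In the remaining cases, Corollary \ref{cor.high} represents the obstruction by a cocharacter $\lambda$. Identify the complement of $B'$ with the unit disc and trivialize $X'$ holomorphically over it. Remove the central fiber and glue it back by
\[
(x,u)\mapsto(\lambda(u)^{\pm1}x,u).
\]
This gives another algebraic fibration, and we may choose its form to agree with the old one over $B'$, up to a multiple of $\beta$. The anticanonical K\"ahler forms on a fiber form a convex set. So by Moser's lemma the boundary loop can be computed in the holomorphic trivializations, and it has been multiplied by $\lambda^{\pm1}$. For one choice of sign it becomes contractible, and Lemma \ref{lem.reconstruct} gives the equivalence.
\end{proof}

We recall the algebraic classification in degree 4 \cite[\S\S7, 10, and Appendix]{HKT}. Consider families over $\bP^1$ with smooth total space, at most one node in each fiber, and monodromy $W(\sD_5)$. The height $h=K_{X/\bP^1}^3$ is even, and there are $2h$ singular fibers. The moduli stack of such families is empty for $h\le6$, has two components for $h=8$ and $h=10$, and has one component for each even $h\ge12$.

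By Lemmas \ref{lem.betti}, \ref{lem.roots}, and \ref{lem.connected}, a symplectic Del Pezzo fibration of degree 4 has monodromy $W(\sD_5)$, so its algebraic model is among these families. If it has $n$ singular fibers, then
\begin{equation}
\label{eqn.numbers}
c_1(X)^3=24-\frac n2,\qquad b_3(X)=n-10.
\end{equation}
The first formula follows from $-K_X=-K_{X/\bP^1}+2F$, and the second from $\chi(X)=16-n$.

\begin{theo}
\label{thm.classification}
Symplectic Del Pezzo fibrations of degree $4$ with $n$ singular fibers exist if and only if $n\ge16$ and $4$ divides $n$. Up to equivalence there are:
\begin{itemize}
\item[(i)] two fibrations when $n=16$ or $n=20$;
\item[(ii)] one fibration when $n\ge24$.
\end{itemize}
The total spaces of inequivalent fibrations are not symplectic deformation equivalent.
\end{theo}

\begin{proof}
Algebraic fibrations in the same component of moduli are equivalent, and they have $b_2=2$ by Lemma \ref{lem.betti}. So Theorem \ref{thm.main} and the algebraic classification give the possible values of $n$, and show that there are at most as many classes as stated. By \eqref{eqn.numbers}, the manifold $X$ determines $n$. For each of $n=16$ and $n=20$, Propositions \ref{prop.examples} and \ref{prop.gw} below exhibit two fibrations whose total spaces are distinguished by Gromov--Witten invariants.
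\end{proof}

\begin{coro}
Let $F$ have degree $4$. Consider relations \eqref{eqn.relation} in which the $L_i$ span $c_1(F)^\perp\otimes\bQ$, up to Hurwitz moves and simultaneous conjugation. There are two of length $16$, two of length $20$, one of each length $24,28,32,\dots$, and no others.
\end{coro}

\begin{proof}
By Proposition \ref{prop.realize}, every such relation comes from an algebraic fibration, and its class is constant on a component of moduli. Conversely, fibrations with the same relation are equivalent, by Proposition \ref{prop.twists}, Lemma \ref{lem.reconstruct}, and Theorem \ref{thm.evans}(iii).
\end{proof}

\section{Fibrations with few singular fibers}
\label{sect.examples}

By \eqref{eqn.numbers}, a fibration of degree 4 has $c_1^3>0$ exactly when $n<48$. We realize these fibrations as complete intersections in scrolls. Models of this kind appear in \cite{HT}, \cite[\S11]{HKT}, and \cite{Tak}; we verify the properties that we use.

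Let
\[
\cE=\bigoplus_{i=0}^4\cO_{\bP^1}(a_i),\qquad a=\sum a_i.
\]
Let $\bP(\cE)$ be the bundle of rank one quotients, with tautological class $\xi$, fiber class $f$, and fiber coordinates $x_0,\dots,x_4$. Take general sections $Q_k$ of $2\xi-d_kf$ for $k=1,2$, where $d_1+d_2=a-2$. The coefficient of $x_ix_j$ in $Q_k$ is a binary form of degree $a_i+a_j-d_k$. For $X=\{Q_1=Q_2=0\}$, adjunction gives
\[
-K_X=\xi,\qquad(-K_X)^3=2a+4.
\]
We consider the following cases. The last column is explained in Proposition \ref{prop.gw}.
\[
\begin{array}{c|c|c|c|c}
\text{case}&n&(a_0,\dots,a_4)&(d_1,d_2)&N\\ \hline
1&16&(1,1,1,1,2)&(2,2)&0\\
2&16&(0,1,1,2,2)&(2,2)&1\\
3&20&(1,1,1,1,1)&(1,2)&0\\
4&20&(0,1,1,1,2)&(1,2)&1\\
5&24&(0,1,1,1,1)&(1,1)&1\\
6&28&(0,0,1,1,1)&(0,1)&2\\
7&32&(0,0,0,1,1)&(0,0)&4\\
8&36&(0,0,0,0,1)&(-1,0)&8\\
9&40&(0,0,0,0,0)&(-1,-1)&16\\
10&44&(-1,0,0,0,0)&(-2,-1)&32
\end{array}
\]
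Cases 1 and 3 are Fano. The first is the blow-up of an intersection of two quadrics in $\bP^5$ along a linear section of genus one. The second is the blow-up of a quadric threefold along its intersection with two further quadrics.

\begin{prop}
\label{prop.examples}
In each case $X$ is smooth. A small perturbation of the projection $X\to\bP^1$ is a symplectic Del Pezzo fibration of degree $4$ with $n$ singular fibers.
\end{prop}

\begin{proof}
The quadrics $q=sQ_1+tQ_2$ are parametrized by the Hirzebruch surface $\bF=\bF_{d_2-d_1}$. Let $E=\{s=0\}$ and let $D=\{\det q=0\}$. We first show that $D$ is smooth.

If $d_1=d_2$, regard $\bF$ as a single stratum and put $d=d_1$. Otherwise use the strata $\bF\smallsetminus E$, with $d=d_1$, and $E$, with $d=d_2$. On a stratum the entries $q_{ij}$ with $a_i+a_j<d$ vanish, and the others move independently in base-point-free linear systems. Let $K$ be the isotropic subspace spanned by the basis vectors with $2a_i<d$. Then $K\cap\ker q=0$ at every point of the stratum. Indeed, $K$ is nonzero only in the following situations:
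\begin{itemize}
\item in cases 2 and 5, where $K$ is a line and $q_{03},q_{04}$ are general linear forms in $s,t$ with constant coefficients;
\item in case 4, where $K$ is a line, $q_{01}$ has no zero off $E$, and $q_{04}$ has no zero on $E$;
\item along $E$ in cases 6 and 10, where $K$ is paired with the remaining basis vectors by a general constant matrix, of size $2\times3$ and $1\times4$ respectively.
\end{itemize}
Up to a unit, $\det q$ is therefore the discriminant of the induced form on $K^\perp/K$. The entries not involving $K$ are unconstrained, so this form varies freely. The symmetric determinant is singular only in codimension three. By Bertini's theorem, the intersection of $D$ with each stratum is a smooth divisor in that stratum, and so $D$ is smooth. Its class $5E+(2a-5d_1)f$ is nef and big, so $D$ is also connected. In particular it contains no fiber.

Suppose that the fiberwise differentials of $Q_1$ and $Q_2$ are dependent at $x\in X$. Then $x\in\ker q_z$ for some $z\in D$. As $D$ is smooth, $q_z$ has corank one, and the differential of $\det q$ at $z$ is a nonzero multiple of $(dq)(x)$. Its vertical component vanishes because $x\in X$. So $z$ is one of the finitely many ramification points of $D$, and the derivative of $q(x)$ along the base is nonzero. The other quadrics of the pencil are smooth at $x$, since $D$ contains no fiber. Hence $X$ is smooth and its projection has finitely many critical points.

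Near each critical point add to the projection a small general affine-linear function, multiplied by a cutoff. The new critical points lie where the map is holomorphic, and they are nondegenerate with distinct values. The fibers remain symplectic. This gives a Lefschetz fibration whose monodromy group in $W$ contains that of the projection. Its image in $\fS_5$ is transitive, since $D$ is connected.

Suppose that $b_2(X)>2$. By Lemmas \ref{lem.betti} and \ref{lem.roots}, the monodromy fixes a line. Then $X$ contains $\bP(\cG)$ for a rank two quotient bundle $\cG$ of $\cE$, of degree $g$, say, with kernel $\cK$. Since $X$ is smooth, the conormal sequence exhibits $\cO(d_1f)\oplus\cO(d_2f)$ as a subbundle of $\cK(\xi)$ on $\bP(\cG)$. Comparing second Chern classes gives
\[
3g+2(a-g)=3(a-2),
\]
so $g=a-6$. But $g\ge a_0+a_1$, which exceeds $a-6$ in every case. Thus $b_2(X)=2$, and \eqref{eqn.numbers} gives $n=40-4a$.
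\end{proof}

We distinguish these manifolds by counting rational curves, as Ruan did for other threefolds \cite{Ruan}. Algebraic and symplectic Gromov--Witten invariants agree \cite{LT}.

\begin{prop}
\label{prop.gw}
In each case, $N$ is the genus zero Gromov--Witten invariant counting curves $C\subset X$ with $f\cdot C=1$ and $c_1(X)\cdot C=0$. When $N\ne0$, the K\"ahler form is not deformation equivalent to a symplectic form in the class $c_1(X)$.
\end{prop}

\begin{proof}
No section of $X\to\bP^1$ has negative $\xi$-degree. In cases 1--9 this is because $\cE$ is nef. In case 10 the only such section of $\bP(\cE)$ is $x_1=\dots=x_4=0$, and $Q_1$ does not vanish on it. Curves in fibers have positive $\xi$-degree. So the stable maps in question are exactly the sections of degree zero.

In cases 1 and 3 there are none. In cases 2 and 4 the only one is $x_1=\dots=x_4=0$. Its normal bundle is the kernel of a general map
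\[
\bigoplus_{i=1}^4\cO(-a_i)\to\cO(-d_1)\oplus\cO(-d_2),
\]
which is $\cO(-1)^2$. So it contributes $1$.

In cases 5--10 all $a_i$ and $d_k$ are at most $1$. Sections of $\bP(\cE)$ of degree zero are the nowhere vanishing elements of $H^0(\cE^\vee)$ up to scale, and they form an open subset of $\bP^{4-a}$. Such a section lies in $X$ when $Q_k(x)=0$ in $H^0(\cO(-d_k))$ for $k=1,2$. These are $4-a$ quadratic equations. They have no solution outside the open subset, since that would give a section of $X$ of negative degree. As $H^1(\cE^\vee)$ and $H^1(\cO(-d_k))$ vanish, the virtual class is the Euler class of these equations. Its degree is $2^{4-a}$.

Finally, a nonzero invariant persists under symplectic deformation and forces a class with $c_1=0$ to have positive area.
\end{proof}

\begin{coro}
\label{cor.fano}
Let $(X,\omega)$ be a closed symplectic six-manifold with $c_1(X)=[\omega]$ which carries a symplectic Del Pezzo fibration of degree $4$. Then $X$ is symplectic deformation equivalent to one of the two Fano threefolds in cases $1$ and $3$.
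\end{coro}

\begin{proof}
We have $c_1(X)^3>0$, so $n<48$. By Theorem \ref{thm.classification}, the fibration is equivalent to one of the ten in the table. Proposition \ref{prop.gw} excludes all but cases 1 and 3.
\end{proof}

\appendix

\section{Loops of symplectomorphisms in degree 6}

Let $F$ be the blow-up of $\bP^2$ at the three coordinate points, and let $T$ be the compact two-torus acting on it. Theorem \ref{thm.evans} gives an abstract isomorphism $\pi_1\Symp(F)\cong\bZ^2$. Here we check that the torus accounts for the whole group.

\begin{prop}
The homomorphism $\pi_1(T)\to\pi_1\Symp(F)$ is an isomorphism.
\end{prop}

\begin{proof}
A loop of symplectomorphisms defines an $F$-bundle $P$ over $S^2$. The restriction $H^2(P,\bZ)\to H^2(F,\bZ)$ is surjective, with kernel generated by the class of a fiber. Choose lifts $H$ of the class of a line and $E_1,E_2,E_3$ of the exceptional classes, and put $k_i=E_i^2H$. Changing the lift $E_i$ does not affect $k_i$. Changing $H$ adds the same integer to all three. The construction is additive under fiber sum, so we obtain a homomorphism
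\[
k\colon\pi_1\Symp(F)\to\bZ^3/\bZ(1,1,1).
\]
For the circle in $T$ with weights $(w_1,w_2,w_3)$, the bundle $P$ is the blow-up of $\bP(\bigoplus\cO(w_i))$ along the three coordinate sections. Hence $k=\pm(w_1,w_2,w_3)$, with a sign depending only on conventions. The composite of $k$ with $\pi_1(T)\to\pi_1\Symp(F)$ is therefore bijective. In particular $k$ is a surjection $\bZ^2\to\bZ^2$, so it is bijective as well.
\end{proof}

\end{document}
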